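\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\one}{\mathbf{1}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Sg}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Vect}{\mathrm{Vec}}
\newcommand{\sVec}{\mathrm{sVec}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Turaev-Viro invariants and the classification of TQFTs]{Turaev-Viro invariants and the classification of (2+1)-dimensional TQFTs}
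\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Turaev-Viro theory is known to be a Reshetikhin-Turaev theory. We show that in characteristic zero the same is true of every (2+1)-dimensional TQFT $Z$ with $\dim Z(S^2)=1$, with no extension to circles assumed. The category involved is modular up to one transparent fermion, and it is determined by the invariants of closed 3-manifolds. The fermion splits off when $Z$ is unitary. It splits off for all $Z$ if and only if every braided fusion category has a spherical structure. We deduce that two spherical fusion categories have the same Turaev-Viro invariants if and only if they are Morita equivalent.
\end{abstract}
\maketitle

\section*{Introduction}
Let $\C$ be a spherical fusion category and $\Zc(\C)$ its Drinfeld center. Building on \cite{BK, Ba2}, Balsam \cite{Ba3} proved that
\begin{equation}\label{e:balsam}
Z_{TV,\C}\cong Z_{RT,\Zc(\C)}
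\end{equation}
as 3-2-1 theories. For closed surfaces and bordisms this was shown independently by Turaev and Virelizier \cite{TV}. The result says that a TQFT defined without reference to surgery is of Reshetikhin-Turaev type. It also promotes an equality of closed 3-manifold invariants to an isomorphism of TQFTs. In this paper we prove both statements without the hypothesis that the TQFT is a state sum, and we prove a converse to \eqref{e:balsam}.

We work over an algebraically closed field $k$ of characteristic zero. A \emph{TQFT} is a symmetric monoidal functor $Z$ from closed oriented surfaces and oriented 3-dimensional bordisms to vector spaces. Nothing is assigned to circles or to embedded links. We call $Z$ \emph{simple} if $\dim Z(S^2)=1$, as is the case for every RT theory. Our main result, Theorem~\ref{t:main}, is that the RT construction gives a bijection
\begin{equation}\label{e:bij}
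\left\{\begin{array}{c}\text{anomaly free signed modular}\\ \text{categories, up to equivalence}\end{array}\right\}
\longrightarrow
\left\{\begin{array}{c}\text{simple TQFTs,}\\ \text{up to isomorphism}\end{array}\right\},
\end{equation}
and that a simple TQFT is determined by its values on closed 3-manifolds. Hyperbolic rational homology spheres are enough.

Signed modular categories are defined in Section~\ref{s:signed}. The basic example is $\B\boxtimes\sVec$ with $\B$ modular, whose RT theory is the usual $Z_{RT,\B}$. We call these examples \emph{split}. We show that the category of a unitary TQFT is split, so every unitary TQFT is a direct sum of RT theories of modular categories. We do not decide whether non-split categories exist. We do prove (Theorem~\ref{t:eno}) that all the categories in \eqref{e:bij} are split if and only if every braided fusion category has a spherical structure. This is the braided case of a question of Etingof, Nikshych and Ostrik \cite{ENO1}, which to our knowledge is open; see \cite{LR} for recent work on its pivotal version.

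The converse to \eqref{e:balsam} is Theorem~\ref{t:tv}. It lists all modular categories whose closed invariants are those of $Z_{TV,\C}$. They are the twists of $\Zc(\C)$ by $\ZZ/2$-gradings, and they need not be Drinfeld centers. It also shows that
\begin{equation}\label{e:morita}
Z_{TV,\C}(M)=Z_{TV,\C'}(M)\text{ for all closed }M
\iff \C,\C'\text{ are Morita equivalent.}
\end{equation}

The closest earlier result is the classification of 3-2-1 theories by modular categories, due to Bartlett, Douglas, Schommer-Pries and Vicary \cite{BDSV} and to Lim \cite{Li}. There the category is given, as the value of the circle, whereas here it has to be found. Juh\'asz \cite{Ju} describes non-extended TQFTs by an algebraic structure that includes a mapping class group representation in every genus. In another direction, a non-semisimple analogue of \eqref{e:balsam} is studied in \cite{BCG}.

As for uniqueness, a modular category is not determined by its modular data \cite{MS}, or even by all links with at most two components \cite{LT}. Closed invariants are known to determine a TQFT whose state spaces are spanned by bounding 3-manifolds \cite[Chapter III]{Tu}, but this spanning condition already fails for the TV theory of $\Vect_{\ZZ/3}$. For Morita equivalences that respect the pivotal structures, the implication from right to left in \eqref{e:morita} is known \cite{TV, FGJS}.

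Several ideas in the proofs come from elsewhere. We use the universal construction of \cite{BHMV}. Semisimplicity comes from the argument of Etingof and Penneys \cite{EP} that a nilpotent endomorphism of nonzero trace forces factorial growth. It applies because the state spaces of a TQFT grow at most exponentially. That gauge orbits of fusion data are closed is due to Hagge and Titsworth \cite{HT}. Our recovery of colors from sums over colorings is modeled on the theory of graph homomorphism numbers \cite{Lo}.

We begin by setting up RT theory for signed modular categories. We then show that any simple TQFT has invariants of colored links, and build a category from them. Next we show that closed manifolds determine the category. The last section combines these results and returns to TV theory.

\section{Signed Modular Categories}\label{s:signed}
This section introduces the categories in \eqref{e:bij} and recalls the RT construction in a form that covers them. Manifolds are smooth, compact and oriented. We follow \cite{EGNO} for fusion categories and \cite{Tu} for ribbon graphs. Gradings need not be faithful.

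An object of a braided category is \emph{transparent} if its double braiding with every object is the identity. An invertible object $J$ of a ribbon category has $\dim J=\pm1$, and its braiding with itself is the scalar $q(J)=\theta_J\dim J$. Two spherical structures on a fusion category differ by a $\ZZ/2$-grading: the dimensions of odd objects change sign, and in the braided case so do their twists. The adjoint subcategory $\Sg_{ad}$ of a fusion category $\Sg$ is the trivial component of its universal grading. We give the category $\sVec$ of super vector spaces the trivial twist, so that the odd line has dimension $-1$.

\begin{definition}
A \emph{signed modular category} is a ribbon fusion category $\Sg$ with exactly two transparent simple objects $\one$ and $f$, such that $\theta_f=1$, $\dim f=-1$ and $f\notin\Sg_{ad}$. It is \emph{split} if it has a $\ZZ/2$-grading in which $f$ is odd.
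\end{definition}

These are slightly degenerate categories of the kind studied in \cite{La}, with the extra condition $f\notin\Sg_{ad}$. In the split case the even part $\B$ is modular and $\Sg\simeq\B\boxtimes\sVec$.

\begin{example}\label{x:twist}
Let $\chi$ be a $\ZZ/2$-grading $\B=\B_0\oplus\B_1$ of a modular category, and put
\[
\B^\chi=(\B_0\boxtimes\one)\oplus(\B_1\boxtimes f)\subset\B\boxtimes\sVec .
\]
As a fusion category this is $\B$, and it has the same twists. The braiding of two odd objects and the dimension of an odd object are multiplied by $-1$. The categories $\B^\chi$ are exactly the even parts of the $\ZZ/2$-gradings of $\B\boxtimes\sVec$ with $f$ odd. So for modular $\B'$, we have $\B'\boxtimes\sVec\simeq\B\boxtimes\sVec$ if and only if $\B'\simeq\B^\chi$ for some $\chi$.
\end{example}

Let $\Sg$ be signed modular. Tensoring with $f$ negates dimensions, so it acts freely on simple objects. Choose representatives $X_a$, $a\in I$, of the orbits, with dimensions $d_a$ and twists $\theta_a$. Put
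\[
\omega=\sum_{a\in I}d_aX_a,\qquad p_\pm=\sum_{a\in I}d_a^2\theta_a^{\pm1},\qquad D^2=\sum_{a\in I}d_a^2\neq0,
\]
and fix the square root $D$. Write $F$ for the evaluation of colored ribbon graphs in $S^3$.

Changing the color of a closed component from $X$ to $f\otimes X$ negates $F$. Hence $2\omega$ acts as the usual Kirby color of $\Sg$, and has the two standard properties \cite{Br, Mu2}. First, strands slide over a component colored by $\omega$. Second, a 0-framed $\omega$-circle around an object $Y$ is $D^2$ times the projector onto the transparent part of $Y$. If $f$ is not a summand of $Y$, this reads
\begin{equation}\label{e:kill}
(\omega\text{-circle around }Y)=D^2\sum_i x_i\circ y_i,
\end{equation}
where $x_i\in\Hom(\one,Y)$ and $y_i\in\Hom(Y,\one)$ are dual bases. It applies to $Y\in\Sg_{ad}$ and to $Y=X_a\otimes X_b^*$.

As in the modular case, these properties and $\theta_f=1$ give $p_+p_-=D^2$, and Kirby's theorem gives an invariant
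\begin{equation}\label{e:tau}
\tau_\Sg(M,\Omega)=D^{-m-1}(D/p_+)^{\sigma(L)}F(L^\omega\cup\Omega).
\end{equation}
Here $M$ is surgery on an $m$-component link $L\subset S^3$ whose linking matrix has signature $\sigma(L)$, and $\Omega\subset M$ is a colored ribbon graph. We extend $\tau_\Sg$ multiplicatively to disconnected manifolds. For $\Sg=\B\boxtimes\sVec$ it gives the RT invariant $\tau_\B$. We call $\Sg$ \emph{anomaly free} if $p_+=p_-$. When we speak of its TQFT we take $D=p_+$.

For $\ba\in I^g$ put $h(\ba)=X_{a_1}\otimes X_{a_1}^*\otimes\dots\otimes X_{a_g}\otimes X_{a_g}^*$ and $d_\ba=\prod_i d_{a_i}$. Suppose that $2g$ strands end on a boundary sphere in the pattern $h(\ba)$. To \emph{add handles} is to attach a 1-handle at each of the $g$ pairs of endpoints and continue the strands along the cores, with product framing. The sphere becomes the standard surface $\Sigma_g$. We use three instances:
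\begin{itemize}
\item $H(x)$ comes from a ball containing $x\colon\one\to h(\ba)$;
\item $\bar H(y)$ is the mirror construction for $y\colon h(\ba)\to\one$;
\item $W(p)$ comes from $S^2\times[0,1]$ containing $p\colon h(\ba)\to h(\ba)$, with handles added at both ends.
\end{itemize}
Suppose an embedded sphere misses the strands, or meets them in two oppositely oriented points. To \emph{cut} along it is to split the manifold open and fill in two balls, which in the second case each contain an unknotted arc.

\begin{lemma}\label{l:top}
\leavevmode
\begin{enumerate}
\item Add handles to an outgoing and an incoming boundary sphere, and glue the two copies of $\Sigma_g$. The cocores of the handles form $g$ spheres, each meeting the strands twice. Cutting along them gives the same result as gluing the two boundary spheres directly.
\item The strands of $W(\id)$ form $g$ circles, and surgery on them gives $\Sigma_g\times[0,1]$.
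\end{enumerate}
\end{lemma}
\begin{proof}
Let $P$ be the sphere with the $2g$ attaching disks removed.

(1) Two corresponding handles $D^2\times[0,1]$ are glued along $\partial D^2\times[0,1]$, and form $S^2\times[0,1]$. So the glued manifold arises by identifying the boundary spheres along $P$ only, which leaves $2g$ spherical holes, and then joining the holes in pairs. Cutting fills the holes with balls instead. This completes the identification of the spheres.

(2) The manifold $W(\id)$ is the union of $P\times[0,1]$ and $g$ solid tori $D^2\times S^1$ whose cores are the circles. Each is attached along $\partial D^2\times(\text{two arcs})$. Surgery replaces it by $\partial D^2\times(\text{square})$, attached along two opposite sides of the square. This is an annulus times $[0,1]$.
\end{proof}

\begin{definition}
Let $\Sg$ be anomaly free. The space $Z_{RT,\Sg}(\Sigma)$ is spanned by the 3-manifolds with boundary $\Sigma$ containing a colored ribbon graph in their interior, modulo the linear combinations on which $\tau_\Sg$ vanishes however they are closed up. Bordisms act by gluing.
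\end{definition}

\begin{lemma}\label{l:rt}
$Z_{RT,\Sg}$ is a simple TQFT. A TQFT $Z$ is isomorphic to it if and only if there are isomorphisms $\Phi\colon\bigoplus_{\ba\in I^g}\Hom(\one,h(\ba))\to Z(\Sigma_g)$, $g\geq0$, such that
\begin{equation}\label{e:recog}
Z(M)(\Phi x_1\otimes\dots\otimes\Phi x_r)=\tau_\Sg\bigl(M\cup H(x_1)\cup\dots\cup H(x_r)\bigr)
\end{equation}
for all $r\geq 0$ and all bordisms $M\colon\Sigma_{g_1}\sqcup\dots\sqcup\Sigma_{g_r}\to\emptyset$.
\end{lemma}
\begin{proof}
This is the usual argument \cite{BHMV, Tu}. Suppose an embedded sphere meets the graph in an object $Y$ with no summand $f$. Split along the sphere and insert balls containing $x_i$ and $y_i$. The original invariant is $D$ times the sum over $i$ of the new ones. For a nonseparating sphere this is \eqref{e:kill}. For a separating sphere it follows from \eqref{e:tau}, since the surgery diagram on one side is a morphism $\one\to Y$.

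With Lemma~\ref{l:top}(1), this rule gives
\[
\tau_\Sg(\bar H(y)\cup H(x))=\delta_{\ba\bb}\,D^{g-1}d_\ba^{-1}\;y\circ x
\]
for $x\colon\one\to h(\ba)$ and $y\colon h(\bb)\to\one$. With Lemma~\ref{l:top}(2), it shows that inside any closed manifold, $\Sigma_g\times[0,1]$ may be replaced by $\sum_{\ba,i}D^{1-g}d_\ba\,\bar H(y_i)\sqcup H(x_i)$. Hence $x\mapsto H(x)$ is an isomorphism onto $Z_{RT,\Sg}(\Sigma_g)$, and disjoint unions of surfaces go to tensor products. So $Z_{RT,\Sg}$ is a simple TQFT satisfying \eqref{e:recog}.

Suppose $(Z,\Phi)$ and $(Z',\Phi')$ both satisfy \eqref{e:recog}. Parametrize each connected surface by some $\Sigma_g$. The maps $\Phi'\Phi^{-1}$ and their tensor products intertwine all bordisms to $\emptyset$, including the duality pairings. They therefore intertwine all bordisms.
\end{proof}

For $\Sg=\B\boxtimes\sVec$, the TQFT $Z_{RT,\B}$ of \cite[Chapter IV]{Tu} satisfies \eqref{e:recog}, so it is $Z_{RT,\Sg}$.

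\section{Colored Links in an Arbitrary TQFT}\label{s:links}
In this section and the next, $Z$ is any simple TQFT. Our first task is to find a finite set of colors and to define invariants of colored links.

Every nonempty 3-manifold contains a ball, so the ball gives nonzero vectors in the line $Z(S^2)$ and in its dual. Thus $\eta=Z(S^3)$ is nonzero. Comparing $S^2\times[0,1]$ with a pair of balls shows that cutting along a sphere multiplies $Z$ by $\eta$.

A \emph{decorated} manifold is a 3-manifold with a chosen union $\Sigma$ of boundary components, called \emph{inner} and regarded as incoming, together with a vector in $Z(\Sigma)$. Only the other components count as its boundary. We evaluate $Z$ on it by inserting the vector.

The functor $S\mapsto Z(S\times S^1)$ is a 2-dimensional TQFT. So $A=Z(S^1\times S^1)$ is a commutative Frobenius algebra, with unit $Z(D^2\times S^1)$ and counit $\epsilon$. We call the second circle factor the \emph{fiber}.

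\begin{lemma}\label{l:growth}
There is a constant $C$ with $\dim Z(\Sigma_g)\leq C^g$ for all $g$.
\end{lemma}
\begin{proof}
We have $\dim Z(\Sigma_g)=Z(\Sigma_g\times S^1)=\epsilon(\kappa^g)$, where $\kappa\in A$ is the handle element. So these integers satisfy a linear recurrence over $k$. As $k$ has characteristic zero, they satisfy one over $\mathbb Q$.
\end{proof}

\begin{lemma}\label{l:torus}
The algebra $A$ is semisimple.
\end{lemma}
\begin{proof}
Otherwise $A$ has a nonzero ideal of square zero. The counit does not vanish on any nonzero ideal, so there is $z\in A$ with $z^2=0$ and $\epsilon(z)=1$.

Let $\beta$ be a braid on $n$ upward strands in a ball. Glue its exterior to the mirror image of its exterior along the $n$ annuli around the strands, and call the result $N(\beta)$. Its boundary is the double of a sphere with $2n$ holes. This surface does not depend on $\beta$ and has genus $2n-1$.

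The core of each annulus is an oriented meridian, framed by the annulus. Remove a neighborhood $D^2\times S^1$ of each core and decorate each new torus by $z$. This gives a vector $v_\beta\in Z(\Sigma_{2n-1})$.

Pair $v_\beta$ with the undecorated mirror image of $N(\beta')$. We obtain the double of the exterior of the closed braid $\beta'^{-1}\beta$, with $z$ inserted along $n$ meridians. A neighborhood of each doubling torus is $(\text{annulus})\times S^1$, and the meridians on it are coherently oriented fibers. If there are $r$ of them, this piece contributes multiplication by $z^r$.

If $\beta$ and $\beta'$ induce different permutations, then $r\geq2$ for some torus and the pairing is zero. If $\beta=\beta'$, the link is trivial. Cutting along $2n-2$ spheres then leaves $n$ copies of $S^2\times S^1$, each with $z$ along a fiber. So the pairing is $\eta^{2-2n}\epsilon(z)^n\neq0$.

Choosing one braid for each permutation, we get $\dim Z(\Sigma_{2n-1})\geq n!$ for all $n$. This contradicts Lemma~\ref{l:growth}.
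\end{proof}

Let $e_a$, $a\in I$, be the primitive idempotents of $A$. Choose square roots $s_a$ of the nonzero numbers $\epsilon(e_a)$, and put $u_a=e_a/s_a$. Then
\begin{equation}\label{e:frob}
u_au_b=\delta_{ab}\,s_a^{-1}u_a,\quad \Delta(u_a)=s_a^{-1}u_a\otimes u_a,\quad \epsilon(u_a)=s_a,\quad 1=\sum_a s_au_a .
\end{equation}

\begin{definition}
Let $L$ be a framed oriented link in a decorated manifold $M$, with components colored by $I$. Identify the torus around each component with $S^1\times S^1$ as an incoming boundary of the exterior. The first factor is the oriented longitude given by the framing, and the fiber is the meridian. Define $Z(M,L)$ as the value of the exterior, with $u_a$ on each torus of color $a$.
\end{definition}

The 0-framed unknot in $S^3$ of color $a$ has value $\epsilon(u_a)=s_a$. Inserting $1\in A$ fills in a solid torus in which the longitude bounds. Thus
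\begin{equation}\label{e:surgery}
Z(\text{surgery on a knot }K)=\sum_a s_a\,Z(K\text{ colored by }a).
\end{equation}

\begin{lemma}\label{l:cut}
Let a sphere in $M$ meet $L$ in two oppositely oriented points, of colors $a$ and $b$. If $a\neq b$ then $Z(M,L)=0$. If $a=b$ and $(M',L')$ is the result of cutting along the sphere, then $Z(M,L)=s_a^{-1}Z(M',L')$.
\end{lemma}
\begin{proof}
Model a neighborhood of the sphere on a round shell in $\mathbb R^3$, with $L$ the upward vertical axis with constant framing. The part of the exterior of $L$ in the shell is $(\text{square})\times S^1$, where $S^1$ rotates about the axis. The orbits are oriented meridians of both strands.

Removing this part leaves the exterior of $L'$, since the exterior of an unknotted arc in a ball is a collar on an annulus. So the exterior of $L$ is that of $L'$ with $(\text{band})\times S^1$ attached, and the band performs an oriented band move on the longitudes of $L'$. Equivalently, it is the exterior of $L'$ with $(\text{pair of pants})\times S^1$ attached.

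If the two points lie on different components of $L$, this piece is the multiplication of $A$. If they lie on the same component, it is the comultiplication. In both cases \eqref{e:frob} gives the claim.
\end{proof}

\section{The Category of a TQFT}\label{s:cat}
We now build a ribbon category from the link invariants of Section~\ref{s:links}, and show that $Z$ is its RT theory.

A \emph{word} is a finite sequence of symbols $X_a$ and $X_a^*$, $a\in I$. Its \emph{degree} in $\ZZ^I$ counts the symbols of each color, with $X_a^*$ counted negatively.

\begin{definition}
A \emph{decorated tangle} from a word $w$ to a word $w'$ is a decorated manifold whose boundary is identified with that of a cube, containing an $I$-colored framed oriented tangle. The ends of the tangle lie on the bottom and top faces and spell $w$ and $w'$. We take decorated tangles up to diffeomorphism relative to the boundary.
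\end{definition}

Linear combinations of decorated tangles form a ribbon category under stacking and juxtaposition. Its braiding, twist and duality are the ordinary tangles in the cube. For an endomorphism $x$ of the empty word, close the cube with a ball and let $\langle x\rangle$ be $\eta^{-1}$ times the value of $Z$. Cutting along a sphere shows that $\langle\,\cdot\,\rangle$ is multiplicative.

Call $x\colon w\to w'$ \emph{negligible} if $\langle\tr(yx)\rangle=0$ for all $y\colon w'\to w$. Negligible morphisms form a tensor ideal. Divide by this ideal, then add direct sums and images of idempotents, and call the result $\T$. It is a $\ZZ^I$-graded ribbon category with $\End(\one)=k$ and nondegenerate trace pairings. The dimension of $X_a$ is $d_a=s_a/\eta$.

We use the notation $h(\ba)$, $H(x)$, $\bar H(y)$, $W(p)$ of Section~\ref{s:signed}, with decorated tangles in place of coupons. Put $s_\ba=\prod_i s_{a_i}$.

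\begin{lemma}\label{l:states}
The map $\Phi(x)=Z(H(x))$ induces an isomorphism
\[
\Phi\colon\bigoplus_{\ba\in I^g}\Hom_\T(\one,h(\ba))\longrightarrow Z(\Sigma_g).
\]
The functionals $\bar\Phi(y)=Z(\bar H(y))$ span $Z(\Sigma_g)^*$.
\end{lemma}
\begin{proof}
Let $v\in Z(\Sigma_g)$. Declare the lower boundary of $W(\id_{h(\ba)})$ inner and decorate it by $v$. The result is $H(x_\ba)$, where $x_\ba$ is the decorated tangle obtained by omitting the upper handles. Lemma~\ref{l:top}(2) and \eqref{e:surgery} give $v=\sum_\ba s_\ba\Phi(x_\ba)$. So the vectors $\Phi(x)$ span, and in the same way so do the functionals $\bar\Phi(y)$.

For $x\colon\one\to h(\ba)$ and $y\colon h(\bb)\to\one$, Lemmas~\ref{l:top}(1) and~\ref{l:cut} give
\begin{equation}\label{e:pair}
\bar\Phi(y)\bigl(\Phi(x)\bigr)=\delta_{\ba\bb}\;\eta\,s_\ba^{-1}\langle yx\rangle .
\end{equation}
Hence $\Phi(\sum_\ba x_\ba)=0$ if and only if every $x_\ba$ is negligible.
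\end{proof}

\begin{lemma}\label{l:ss}
The category $\T$ is semisimple, and its simple objects have nonzero dimension.
\end{lemma}
\begin{proof}
A word of degree zero is isomorphic, by a braid, to some $h(\ba)$. By duality and Lemmas~\ref{l:growth} and~\ref{l:states}, the dimension of $\Hom(w,w')$ is at most exponential in the lengths of $w$ and $w'$. So for every object $Y$, $\dim\End(Y^{\otimes n})$ is finite and at most exponential in $n$.

We now argue as in \cite{EP}. Suppose $\End(Y)$ is not semisimple. Its trace form is nondegenerate, so it contains $z$ with $z^2=0$ and $\tr z=1$. For braids $\beta,\beta'$, the number $\tr(\beta'^{-1}\beta\, z^{\otimes n})$ is 1 if $\beta=\beta'$. It is 0 if their permutations differ, since two coupons $z$ then lie on one component. So $\dim\End(Y^{\otimes n})\geq n!$, a contradiction.

All endomorphism algebras are thus semisimple, and so is $\T$. The last claim follows from nondegeneracy of the trace.
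\end{proof}

Put $\omega=\sum_a d_aX_a$. By \eqref{e:surgery}, coloring a knot by $\eta\omega$ has the same effect as surgery on it. Unknots with framings $0$ and $\pm1$ give
\begin{equation}\label{e:gauss}
\sum_a d_a^2=\eta^{-2},\qquad \sum_a d_a\tr(\theta_{X_a}^{\pm1})=\eta^{-1}.
\end{equation}
Let $\Lambda_Y\in\End(Y)$ be $\eta^2$ times the 0-framed $\omega$-circle around $Y$, and put $\nu(Y)=\tr\Lambda_Y$. Then $\nu(Y)$ is the value of $Z$ on $S^2\times S^1$ with $Y$ running along a fiber.

\begin{lemma}\label{l:nu}
If $Y$ has degree zero, then $\nu(Y)=\dim\Hom(\one,Y)$. Moreover $\nu(X_a\otimes X_b^*)=\delta_{ab}$.
\end{lemma}
\begin{proof}
The second claim is Lemma~\ref{l:cut}. For the first, $\nu$ is additive and $\nu(\one)=1$. So let $Y\not\cong\one$ be simple of degree zero. It is the image of an idempotent $p\in\End(h(\ba))$ for some $\ba$. Represent $p$ by a combination of decorated tangles.

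By Lemmas~\ref{l:top}(1) and~\ref{l:cut}, the matrix element of $Z(W(p))$ between $\Phi(x)$ and $\bar\Phi(y)$ vanishes unless the colors match, and then it is a multiple of $\langle ypx\rangle=0$. By Lemma~\ref{l:states}, $Z(W(p))=0$. Its trace is computed by gluing the two ends of $W(p)$ together, and the same two lemmas show that it is $s_\ba^{-1}\nu(Y)$. Hence $\nu(Y)=0$.
\end{proof}

\begin{lemma}\label{l:structure}
\leavevmode
\begin{enumerate}
\item A transparent simple object of $\T$ is invertible, has twist 1, and is determined up to isomorphism by its degree.
\item Each $X_a$ is simple. Every simple object is isomorphic to $J\otimes X_a$ for a unique $a\in I$ and a unique transparent simple object $J$.
\end{enumerate}
\end{lemma}
\begin{proof}
Sliding strands over a surgery circle is a diffeomorphism. Therefore
\[
c_{Y',Y}\,c_{Y,Y'}\,(\Lambda_Y\otimes\id_{Y'})=\Lambda_Y\otimes\id_{Y'}
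\]
for words, and by naturality for all objects. So a simple object $J$ with $\nu(J)\neq0$ is transparent. Conversely, a circle can be pulled off a transparent simple object $J$, so $\nu(J)=\dim J\neq0$ by \eqref{e:gauss}.

(1) By Lemma~\ref{l:nu}, the only transparent simple object of degree zero is $\one$. If $J$ and $J'$ are transparent, simple and of equal degree, then $J\otimes J'^*$ is therefore a nonzero sum of copies of $\one$. So $J\cong J'$ and $J\otimes J^*\cong\one$. Surgery on a $(-1)$-framed circle around $J$ produces $\theta_J$. This circle can be pulled off $J$, after which the surgery has no effect. Thus $\theta_J=1$.

(2) Lemma~\ref{l:nu} gives $\dim\End(X_a)=1$. Let $Y$ be simple. The solid tori with cores colored by the $a\in I$ give a basis of the state space of the torus, because the exterior of the core is a collar. Expand the solid torus with core $Y$ in this basis, with coefficients $\lambda_a$. Gluing on a solid torus with core $Y^*$ gives
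\[
1=\nu(Y\otimes Y^*)=\sum_a\lambda_a\,\nu(X_a\otimes Y^*).
\]
So some $X_a\otimes Y^*$ has a simple summand $J$ with $\nu(J)\neq0$. This $J$ is transparent, hence invertible, and $Y\cong J^*\otimes X_a$.

Finally, suppose $X_a\cong J\otimes X_b$. Then $\nu(X_a\otimes X_b^*)=\dim J\cdot\nu(X_b\otimes X_b^*)\neq0$, so $a=b$. Then $J$ has degree zero, so $J\cong\one$.
\end{proof}

\begin{theorem}\label{t:exist}
Every simple TQFT $Z$ is isomorphic to $Z_{RT,\Sg}$ for some anomaly free signed modular category $\Sg$.
\end{theorem}
\begin{proof}
By Lemma~\ref{l:structure}, the transparent simple objects $J_\gamma$ are indexed by a subgroup $\Gamma\subset\ZZ^I$. Let $\Gamma^+\subset\Gamma$ be the subgroup on which $\dim J_\gamma=1$. It has index 1 or 2. The quadratic form $q$ is trivial on $\Gamma^+$. By the classification of pointed braided categories \cite{JS}, we may choose associative and commutative isomorphisms $J_\gamma\otimes J_\delta\cong J_{\gamma+\delta}$ for $\gamma,\delta\in\Gamma^+$.

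Form the de-equivariantization $\bar\T$, as in \cite{Br}. It has the objects of $\T$, and
\[
\Hom_{\bar\T}(Y,Y')=\bigoplus_{\gamma\in\Gamma^+}\Hom_\T(Y,J_\gamma\otimes Y').
\]
For degree reasons only finitely many terms are nonzero. The $J_\gamma$ are transparent with trivial twist, so $\bar\T$ is ribbon and $\T\to\bar\T$ is a faithful ribbon functor.

The group $\Gamma^+$ acts freely on simple objects. So simple objects stay simple in $\bar\T$, and two become isomorphic exactly when they lie in one orbit. By Lemma~\ref{l:structure}(2), $\bar\T$ is a fusion category. It is graded by $\ZZ^I/\Gamma^+$, and its transparent simple objects form the group $\Gamma/\Gamma^+$.

If $\Gamma=\Gamma^+$, then $\bar\T$ is modular and we put $\Sg=\bar\T\boxtimes\sVec$. Otherwise we put $\Sg=\bar\T$. Its nontrivial transparent simple object $f$ has twist 1 and dimension $-1$. It has nonzero degree, so $f\notin\Sg_{ad}$. In both cases $\Sg$ is signed modular, with representatives $X_a$. By \eqref{e:gauss} it is anomaly free, with $D=\eta^{-1}$.

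For degree reasons $\Hom_\Sg(\one,h(\ba))=\Hom_\T(\one,h(\ba))$, so Lemma~\ref{l:states} provides the isomorphisms $\Phi$ required in Lemma~\ref{l:rt}. To check \eqref{e:recog} we may assume $M$ connected. Present $M\cup H(x_1)\cup\dots\cup H(x_r)$ as surgery on an $m$-component link $L\subset S^3$, together with a ribbon graph $\Omega$ whose coupons are the $x_j$. By \eqref{e:surgery}, the left side of \eqref{e:recog} is $\eta^{m+1}\langle L^\omega\cup\Omega\rangle$. This is \eqref{e:tau}.
\end{proof}

A TQFT over $\mathbb C$ is \emph{unitary} if it takes values in Hilbert spaces, with unitary monoidal structure, and reversing a bordism gives the adjoint map.

\begin{theorem}\label{t:unitary}
A simple unitary TQFT is isomorphic to $Z_{RT,\B}$ for a modular category $\B$ with positive dimensions.
\end{theorem}
\begin{proof}
Since $S^3$ is the double of a ball, $\eta>0$. The inner product and the reflection of the first factor of $S^1\times S^1$ give an antilinear algebra involution $*$ of $A$, with $\epsilon(z^*z)=\|z\|^2$. Hence $e_a^*=e_a$ and $\epsilon(e_a)>0$. Choose $s_a>0$, so that $u_a^*=u_a$.

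For a decorated tangle $x$, define $x^\dagger$ by reflecting $x$ from top to bottom, reversing its strands, and replacing the inner vector by its adjoint. This reverses longitudes and preserves meridians. Since $u_a^*=u_a$, the functional $\bar\Phi(x^\dagger)$ is adjoint to $\Phi(x)$. In particular $\dagger$ conjugates $\langle\,\cdot\,\rangle$, so it preserves negligible morphisms.

By \eqref{e:pair}, $\langle x^\dagger x\rangle=\eta^{-1}s_\ba\|\Phi(x)\|^2$ for $x\colon\one\to h(\ba)$. Bending and braiding the legs, we find $\tr(x^\dagger x)>0$ for every nonzero $x\in\End_\T(w)$. So $\End_\T(w)$ is a $C^*$-algebra, and its minimal projections have positive trace. All simple objects of $\T$ therefore have positive dimension. Thus $\Gamma=\Gamma^+$, and we may take $\B=\bar\T$.
\end{proof}

\section{Closed Manifolds Determine the Category}\label{s:unique}
We turn to uniqueness. The categories in this section may be anomalous.

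\begin{theorem}\label{t:unique}
Let $\Sg$ and $\Sg'$ be signed modular categories, with chosen square roots $D$ and $D'$. If $\tau_\Sg(M)=\tau_{\Sg'}(M)$ for every hyperbolic rational homology sphere $M$, then $D=D'$ and $\Sg\simeq\Sg'$ as ribbon categories.
\end{theorem}
\begin{proof}
We recover in turn the values of $\omega$-colored links, the values of all colored links, and the category. Primes refer to $\Sg'$.

\subsection*{Surgery links}
By Vafa's theorem there is $N\geq1$ such that $\theta^N=1$ in both categories. So $F(L^\omega)$ and $F'(L^\omega)$ depend on the framings only modulo $N$.

Let $M$ be any rational homology sphere. By \cite{My}, it contains a null-homotopic knot $K$ with hyperbolic complement. To a surgery link for $M$, add $K$ with its Seifert framing in $M$, and a meridian of $K$ with framing $-n$. This presents the $1/n$ surgery $M_n$ on $K$. We have $M_0=M$ and $H_1(M_n)\cong H_1(M)$.

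The determinant of the linking matrix is affine in $n$ and has absolute value $|H_1(M)|$ at every integer, so it is a nonzero constant. The signature is therefore independent of $n$. By \eqref{e:tau}, each invariant takes the same value on $M_n$ and $M$ when $N$ divides $n$. By Thurston's Dehn surgery theorem, $M_n$ is hyperbolic for large $n$. So $\tau_\Sg=\tau_{\Sg'}$ on all rational homology spheres.

The sphere $S^3$ gives $D=D'$. Surgery on the $N$-framed unknot has invariant $D/p_+$, so $p_+=p_+'$. Any linking matrix becomes nondegenerate after we add a large multiple of $N$ to all framings. Hence
\begin{equation}\label{e:omega}
F(L^\omega)=F'(L^\omega)\qquad\text{for every framed link }L\subset S^3 .
\end{equation}

\subsection*{Colored links}
In both categories choose $X_0=\one$ as one of the representatives. Let $S_{ab}$ be the value of the colored Hopf link, and put $\hat S_{ab}=S_{ab}/(d_ad_b)$. Taking the trace of \eqref{e:kill} for $X_a\otimes X_c^*$ gives $\sum_bS_{ab}S_{c^*b}=D^2\delta_{ac}$. So $\hat S$ is invertible, and
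\begin{equation}\label{e:dims}
\sum_b\hat S_{ab}\,d_b^2=D^2\delta_{a0}.
\end{equation}

Let $n=|I|$. Consider framed oriented links $L$ in which each component $K$ has a label $\ell(K)\in\{1,\dots,n\}$. They form a monoid under split union. A map $\phi\colon\{1,\dots,n\}\to I$ turns labels into colors, and defines a character of this monoid,
\[
\lambda_\phi(L)=F(L,\phi\circ\ell)\Big/\prod_K d_{\phi(\ell(K))}.
\]
We claim that the function $\Theta=\sum_\phi\bigl(\prod_id_{\phi(i)}^2\bigr)\lambda_\phi$ is the same for $\Sg$ and $\Sg'$.

Split 0-framed unknots do not change $\lambda_\phi$, so we may assume that each label $i$ occurs $m_i\geq1$ times. Join the components labeled $i$ into one knot by $m_i-1$ oriented bands, and put a 0-framed circle around each band. Doing this for all $i$ gives a link $L_\sharp$. By \eqref{e:kill}, an $\omega$-circle around a band of color $a$ cuts the band and contributes $D^2/d_a$. Thus
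\[
F(L_\sharp^\omega)=D^{2\sum_i(m_i-1)}\sum_\phi\prod_i d_{\phi(i)}^{\,2-m_i}\;F(L,\phi\circ\ell)=D^{2\sum_i(m_i-1)}\,\Theta(L),
\]
and the claim follows from \eqref{e:omega}.

Fix a bijection $\phi_0\colon\{1,\dots,n\}\to I$. The rows of $\hat S$ are distinct. So evaluation on Hopf links shows that any map to $I$ or to $I'$ with character $\lambda_{\phi_0}$ is injective. The coefficient of $\lambda_{\phi_0}$ in $\Theta$ is therefore a positive integer times $\prod_ad_a^2$, which is nonzero.

Distinct characters of a monoid are linearly independent. Hence $\lambda_{\phi_0}=\lambda'_{\phi'}$ for some injective $\phi'\colon\{1,\dots,n\}\to I'$. By symmetry $|I|=|I'|$. We use $\phi_0$ and $\phi'$ to identify $I$ with $I'$.

Now $\hat S=\hat S'$. The unique row of ones is that of $0$, so \eqref{e:dims} gives $d_a^2=d_a'^{\,2}$. Replacing $X'_a$ by $f\otimes X'_a$ negates $d'_a$ and does not change $\lambda'_{\phi'}$. So we may assume $d_a=d_a'$ for all $a$. Match $X_a$ with $X_a'$ and $f\otimes X_a$ with $f\otimes X'_a$. Under this bijection of simple objects, all colored link invariants of $\Sg$ and $\Sg'$ agree.

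\subsection*{The category}
From now on $i,j,l$ run over all simple objects. Dimensions and twists agree, as they are read off from unknots. The trace of the $\omega$-circle around $Y=X_i\otimes X_j\otimes X_l^*$ is a link invariant, and it equals $D^2(N_{ij}^l-N_{ij}^{f\otimes l})$. Since $f\notin\Sg_{ad}$, at most one of these two multiplicities is nonzero. So the fusion rules agree.

Choose bases $v_\alpha$ of the spaces $\Hom(X_l,X_i\otimes X_j)$, with dual bases $v^\alpha$ of $\Hom(X_i\otimes X_j,X_l)$. The matrices of the associator, the braiding and their inverses form a point $x$ in a representation $U$ of the reductive group $G=\prod_{i,j,l}GL(N_{ij}^l)$. Here $U$ is a direct sum of spaces of mixed tensors. In the same way $\Sg'$ gives $x'\in U$. An element of $G$ carrying $x$ to $x'$ defines a braided equivalence that preserves labels, and hence twists. So it is enough to show that $Gx=Gx'$.

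We first show that all invariant polynomials agree on $x$ and $x'$. By the first fundamental theorem of invariant theory, $k[U]^G$ is spanned by complete contractions of products of the tensors. Each matrix entry is $d_l^{-1}$, for some $l$, times the value of a tetrahedral or theta-shaped ribbon graph with coupons of the form $v_\alpha$ and $v^\beta$. Up to such factors, a complete contraction is therefore the value of a split union of these graphs, with the coupons matched in pairs $(v_\alpha,v^\alpha)$ and each $\alpha$ summed over.

Bending one leg turns $v_\alpha$ and $v^\alpha$ into bases of $\Hom(\one,Y)$ and $\Hom(Y,\one)$, which are dual up to the factor $d_l$. Move the two coupons by an isotopy until one is directly above the other. Since $N_{ij}^l\neq0$, the object $Y$ has no summand $f$. By \eqref{e:kill}, the sum over $\alpha$ replaces the pair by three strands inside an $\omega$-circle, times $d_l/D^2$. When all pairs have been removed, what remains is a colored link. The isotopies can be chosen to depend only on the contraction. So the contraction has the same value on $x$ and $x'$, and the closures of $Gx$ and $Gx'$ meet.

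It remains to see that these orbits are closed, for which we follow \cite{HT}. A point $y\in\overline{Gx}$ satisfies the pentagon, hexagon and inverse relations. So it defines a semisimple braided category with the same fusion rules. This category has the unit $X_0$, because $X_0\otimes X_0\cong X_0$ and tensoring with $X_0$ is an equivalence.

Consider the entry of the associator of $(X_i,X_{i^*},X_i)$ with both intermediate objects equal to $X_0$. Its product with the corresponding entry of the inverse is $G$-invariant and nonzero at $x$. It is therefore nonzero at $y$. So the zigzag composites are invertible and $X_i$ has duals (see \cite[Lemma 2.1]{EP}). Thus $y$ defines a fusion category.

Let $G_0\subset G$ be the torus of elements that act on $\Hom(X_l,X_i\otimes X_j)$ by scalars of the form $t_it_j/t_l$. It acts trivially on $U$. An element of the stabilizer of $y$ is a tensor autoequivalence, which is isomorphic to the identity exactly when the element lies in $G_0$. A fusion category has finitely many tensor autoequivalences up to isomorphism \cite[Theorem 2.31]{ENO1}. So every orbit in $\overline{Gx}$ has dimension $\dim G-\dim G_0$. An orbit in the boundary of $Gx$ would have smaller dimension. Hence $Gx$ is closed, and likewise $Gx'$.
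\end{proof}

The last step, applied to $\B\boxtimes\sVec$, also shows that a modular category $\B$ is determined up to ribbon equivalence by its invariants of all colored framed links in $S^3$. By \cite{LT}, links with at most two components do not suffice.

\section{Equivalence of Theories}\label{s:final}
We can now assemble the classification and apply it to Turaev-Viro theory.

\begin{theorem}\label{t:main}
\leavevmode
\begin{enumerate}
\item The assignment $\Sg\mapsto Z_{RT,\Sg}$ is a bijection from ribbon equivalence classes of anomaly free signed modular categories to isomorphism classes of simple TQFTs.
\item Two simple TQFTs that agree on hyperbolic rational homology spheres are isomorphic.
\item A TQFT $Z$ is a direct sum of theories $Z_{RT,\Sg}$ if and only if the algebra $Z(S^2)$ is semisimple. Every unitary TQFT is a direct sum of RT theories of modular categories.
\end{enumerate}
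\end{theorem}
\begin{proof}
Parts (1) and (2) follow from Lemma~\ref{l:rt} and Theorems~\ref{t:exist} and~\ref{t:unique}. By \cite{Sa}, direct sum decompositions of $Z$ correspond to those of the commutative Frobenius algebra $Z(S^2)$. This gives the first claim of (3). If $Z$ is unitary, then $Z(S^2)$ is a commutative $C^*$-algebra. It is then semisimple with self-adjoint idempotents, so the summands of $Z$ are unitary and Theorem~\ref{t:unitary} applies.
\end{proof}

One would like to replace signed modular categories by modular ones in the existence statement. The next theorem says exactly what this requires.

\begin{theorem}\label{t:eno}
The following are equivalent.
\begin{enumerate}
\item Every simple TQFT is the RT theory of a modular category.
\item Every braided fusion category has a spherical structure.
\end{enumerate}
\end{theorem}
\begin{proof}
By Theorem~\ref{t:main}, (1) says that every anomaly free signed modular category is split.

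We use an auxiliary ribbon category. Let $V_0,\dots,V_4$ be the simple objects of $SU(2)_4$. Take its product with the pointed category on $\ZZ/4$ with $q(m)=e^{2\pi im^2/8}$, both with positive dimensions.\footnote{These categories are defined over $\overline{\mathbb Q}$, and hence over $k$.} Let $\R$ be the subcategory spanned by the $V_j\boxtimes m$ with $j\equiv m \pmod 2$, and put $\psi=V_4\boxtimes2$. It has order two, $\dim\psi=1$ and $\theta_\psi=-1$. Its double braiding with $V_j\boxtimes m$ is $(-1)^{j+m}$, so it is transparent in $\R$.

The object $\psi$ has degree 2 in the $\ZZ/4$-grading by $m$. However, it is even in every $\ZZ/2$-grading of $\R$. Indeed, it is the product of $V_0\boxtimes2\subset(V_1\boxtimes1)^{\otimes2}$ and $V_4\boxtimes0\subset(V_2\boxtimes0)^{\otimes2}$.

Assume (2), and let $\Sg$ be signed modular. The object $f\boxtimes\psi$ of $\Sg\boxtimes\R$ is transparent, of order two, and has $q=1$. De-equivariantizing by it gives a braided fusion category that contains $\Sg$ and $\R$ as fusion subcategories, with $f\cong\psi$. Choose a spherical structure on this category. On $\R$ it differs from the given one by a $\ZZ/2$-grading, so it gives $\psi$ dimension 1. On $\Sg$ it therefore differs from the given one by a grading in which $f$ is odd. So $\Sg$ is split.

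Assume (1), and let $\A$ be a braided fusion category. Let $\tilde\A$ be its sphericalization \cite{ENO1}, \cite[Section 7.21]{EGNO}. This is the spherical fusion category of pairs $(X,j\colon X\cong X^{**})$ such that $j^{**}j$ is the canonical isomorphism $X\cong X^{****}$. Each simple object of $\A$ has two lifts. They are exchanged by $b=(\one,-1)$, which has dimension $-1$. The braiding lifts to $\tilde\A$ by naturality. Then $b$ is transparent with $q(b)=1$, so $\theta_b=-1$.

Put $\E=\tilde\A\boxtimes\R$ and $f=b\boxtimes\psi$, so that $\theta_f=1$ and $\dim f=-1$. Embed $\E$ in the modular category $\Zc(\E)$, and let $\Sg\supset\E$ be the centralizer of $f$ there. By the double centralizer theorem \cite{Mu2}, the transparent simple objects of $\Sg$ are $\one$ and $f$. The $\ZZ/4$-grading of $\E$ pulls back to $\Zc(\E)$, so $f\notin\Sg_{ad}$. Thus $\Sg$ is signed modular.

The two Gauss sums of $\Zc(\E)$ are equal \cite{Mu1}. In each of them the simple objects outside $\Sg$ cancel in pairs $X$, $f\otimes X$. So $\Sg$ is anomaly free, and by (1) it has a $\ZZ/2$-grading with $f$ odd. Since $\psi$ is even, $b$ is odd. The even part of $\tilde\A$ then maps equivalently onto $\A$, and it is spherical.
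\end{proof}

\begin{theorem}\label{t:modular}
Let $\B$ and $\B'$ be modular categories, with chosen square roots $D$ and $D'$. Then $\tau_\B=\tau_{\B'}$ on all closed 3-manifolds if and only if $D=D'$ and $\B'\simeq\B^\chi$ as ribbon categories for some $\ZZ/2$-grading $\chi$. If this holds, $k=\mathbb C$, and both categories have positive dimensions, then $\B'\simeq\B$.
\end{theorem}
\begin{proof}
The invariant $\tau_\B$ depends only on $\B\boxtimes\sVec$ and $D$. Apply Theorem~\ref{t:unique} and Example~\ref{x:twist}. A nontrivial $\chi$ negates some dimension, which gives the last claim.
\end{proof}

For the final theorem we need two facts about a spherical fusion category $\C$. Its center is modular, with $p_+=p_-=\dim\C$ \cite{Mu1}. For closed $M$ we have $Z_{TV,\C}(M)=\tau_{\Zc(\C)}(M)$, with $D=\dim\C$ \cite[Theorem 4.8]{Ba2}, \cite{TV}.

\begin{theorem}\label{t:tv}
Let $\C$ and $\C'$ be spherical fusion categories.
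\begin{enumerate}
\item Every TQFT that agrees with $Z_{TV,\C}$ on closed 3-manifolds is isomorphic to $Z_{RT,\Zc(\C)}$.
\item A modular category $\B$ satisfies $\tau_\B=Z_{TV,\C}$ on closed 3-manifolds if and only if $D=\dim\C$ and $\B\simeq\Zc(\C)^\chi$ for some $\ZZ/2$-grading $\chi$.
\item The theories $Z_{TV,\C}$ and $Z_{TV,\C'}$ agree on closed 3-manifolds if and only if $\C$ and $\C'$ are Morita equivalent as fusion categories.
\end{enumerate}
\end{theorem}
\begin{proof}
A TQFT $Z$ as in (1) is simple, since $\dim Z(S^2)=Z(S^2\times S^1)=1$. So (1) follows from Theorem~\ref{t:main}, and (2) from Theorem~\ref{t:modular}.

For (3), put $\B=\Zc(\C)$ and $\B'=\Zc(\C')$. By \cite[Theorem 3.1]{ENO2}, $\C$ and $\C'$ are Morita equivalent if and only if $\B\simeq\B'$ as braided categories. For a $\ZZ/2$-grading $\chi$ of $\B$, write $\chi(X)=(-1)^{|X|}$. Since $\B$ is modular, there is an invertible object $u$ with $u\otimes u\cong\one$ whose double braiding with each simple $X$ is $\chi(X)$ \cite{GN}.

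Suppose the invariants agree, so that $\B'\simeq\B^\chi$. Put $t=q(u)^{-1}$, a fourth root of unity. Let $\PP$ be the nondegenerate pointed braided category on $(\ZZ/2)^2=\{\one,f,v,vf\}$ with $q(f)=-1$ and $q(v)=q(vf)=t$. The object $u\boxtimes v$ of $\B\boxtimes\PP$ has order two and $q=1$. De-equivariantize its centralizer, and call the result $\mathcal Q$.

The simple objects $X\boxtimes f^{|X|}$ lie in this centralizer and meet each orbit of $u\boxtimes v$ in it exactly once. The orbits are free, so $\mathcal Q\simeq\B^\chi$ as braided categories. By \cite[Section 5]{DMNO}, $\mathcal Q$ and $\B\boxtimes\PP$ have the same Witt class, and the trivial class consists exactly of the Drinfeld centers. Hence $\PP$ is a center. It then has an isotropic subgroup of order two, which forces $t=1$.

For $t=1$, the objects $X\boxtimes(vf)^{|X|}$ also lie in the centralizer and meet each orbit once. Since $q(vf)=1$, they span a braided subcategory equivalent to $\B$. So $\B\simeq\mathcal Q\simeq\B'$ as braided categories.

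Conversely, suppose $\B$ and $\B'$ are the same braided category. Their spherical structures differ by a grading $\chi$. The numbers $\dim\C$ and $\dim\C'$ have equal squares and are totally positive \cite[Theorem 2.3]{ENO1}, so $p_+=D=D'=p'_+$. Substituting $X\mapsto u\otimes X$ in the Gauss sum gives $p_+=\theta_up_+'$. Hence $\theta_u=1$, and the double braiding of $u$ with itself is $\theta_u^2=1$.

Let $L$ be a framed link with linking matrix $(n_{ij})$. Passing from $\B$ to $\B'$ multiplies the term of $F(L^\omega)$ with colors $(Y_i)$ by $\prod_i\chi(Y_i)^{n_{ii}}$. Choose a characteristic sublink $C$, so that $\sum_{j\in C}n_{ij}\equiv n_{ii}\pmod2$ for all $i$. Tensoring the colors on $C$ with $u$ permutes the terms of $F(L^\omega)$. Unlinking the $u$-colored copy of $C$ shows that it multiplies each term by the same sign $\prod_i\chi(Y_i)^{n_{ii}}$, since the factors $\dim u$ occur in pairs. Hence $F'(L^\omega)=F(L^\omega)$, and the invariants agree.
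\end{proof}

Applied to $Z_{TV,\C}$ itself, part (1) recovers \eqref{e:balsam} for closed surfaces and bordisms from the closed case alone. We finish with three examples that show the limits of these statements.

\begin{example}
The twist in Theorem~\ref{t:tv}(2) cannot be omitted. The center of $\Vect_{\ZZ/2}$ has simple objects $\one,e,m,em$, with $q=1,1,1,-1$. Let $e$ and $m$ be odd. In the twisted category $\B$, all three nontrivial simple objects have $q=-1$, so $\B$ is not a Drinfeld center. Nevertheless $Z_{RT,\B}\cong Z_{TV,\Vect_{\ZZ/2}}$ as TQFTs. The two 3-2-1 theories are inequivalent, since they assign inequivalent braided categories to the circle.
\end{example}

\begin{example}
Integral homology spheres do not suffice in Theorem~\ref{t:main}(2). For a finite group $G$ and connected $M$, we have $Z_{TV,\Vect_G}(M)=|\Hom(\pi_1M,G)|/|G|$. The groups $\ZZ/4$ and $(\ZZ/2)^2$ both give $1/4$ on integral homology spheres, but they differ on $\mathbb{RP}^3$.
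\end{example}

\begin{example}
Theorem~\ref{t:main}(2) fails in every characteristic $p>0$. Take a prime $\ell\equiv1\pmod p$. Then $Z_{TV,\Vect_{\ZZ/\ell}}(M)$ is a power of $\ell$, and so equals 1, for every closed $M$. The theory is not trivial, since the torus has a state space of dimension $\ell^2$.
\end{example}

\begin{thebibliography}{BHMV}
\bibitem[BK]{BK} B. Balsam and A. Kirillov, Jr., \emph{Turaev-Viro invariants as an extended TQFT}, arXiv:1004.1533.
\bibitem[Ba2]{Ba2} B. Balsam, \emph{Turaev-Viro invariants as an extended TQFT II}, arXiv:1010.1222.
\bibitem[Ba3]{Ba3} B. Balsam, \emph{Turaev-Viro invariants as an extended TQFT III}, arXiv:1012.0560.
\bibitem[BDSV]{BDSV} B. Bartlett, C. Douglas, C. Schommer-Pries and J. Vicary, \emph{Modular categories as representations of the 3-dimensional bordism 2-category}, arXiv:1509.06811.
\bibitem[BHMV]{BHMV} C. Blanchet, N. Habegger, G. Masbaum and P. Vogel, \emph{Topological quantum field theories derived from the Kauffman bracket}, Topology 34 (1995).
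\bibitem[BCG]{BCG} N. Bridges, S. Cui and N. Geer, \emph{Chromatic spherical and renormalized Reshetikhin-Turaev invariants for Drinfeld centers}, arXiv:2611.06708.
\bibitem[Br]{Br} A. Brugui\`eres, \emph{Cat\'egories pr\'emodulaires, modularisations et invariants des vari\'et\'es de dimension 3}, Math. Ann. 316 (2000).
\bibitem[DMNO]{DMNO} A. Davydov, M. M\"uger, D. Nikshych and V. Ostrik, \emph{The Witt group of non-degenerate braided fusion categories}, J. Reine Angew. Math. 677 (2013).
\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik, \emph{Tensor categories}, Amer. Math. Soc., 2015.
\bibitem[ENO1]{ENO1} P. Etingof, D. Nikshych and V. Ostrik, \emph{On fusion categories}, Ann. of Math. 162 (2005).
\bibitem[ENO2]{ENO2} P. Etingof, D. Nikshych and V. Ostrik, \emph{Weakly group-theoretical and solvable fusion categories}, Adv. Math. 226 (2011).
\bibitem[EP]{EP} P. Etingof and D. Penneys, \emph{Rigidity of non-negligible objects of moderate growth in braided categories}, arXiv:2412.17681.
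\bibitem[FGJS]{FGJS} J. Fuchs, C. Galindo, D. Jaklitsch and C. Schweigert, \emph{A manifestly Morita-invariant construction of Turaev-Viro invariants}, arXiv:2407.10018.
\bibitem[GN]{GN} S. Gelaki and D. Nikshych, \emph{Nilpotent fusion categories}, Adv. Math. 217 (2008).
\bibitem[HT]{HT} T. Hagge and M. Titsworth, \emph{Geometric invariants for fusion categories}, arXiv:1509.03275.
\bibitem[JS]{JS} A. Joyal and R. Street, \emph{Braided tensor categories}, Adv. Math. 102 (1993).
\bibitem[Ju]{Ju} A. Juh\'asz, \emph{Defining and classifying TQFTs via surgery}, Quantum Topol. 9 (2018).
\bibitem[La]{La} A. Lacabanne, \emph{Slightly degenerate categories and $\ZZ$-modular data}, Int. Math. Res. Not. (2021).
\bibitem[LR]{LR} E. Li and Y. Ruan, \emph{Property F and weak integrality of braided fusion categories}, arXiv:2611.06505.
\bibitem[Lim]{Li} G. Lim, \emph{All once-extended 3D TQFTs are Reshetikhin--Turaev theories}, arXiv:2608.26068.
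\bibitem[Lo]{Lo} L. Lov\'asz, \emph{The rank of connection matrices and the dimension of graph algebras}, European J. Combin. 27 (2006).
\bibitem[LT]{LT} R. Luo and J. Tian, \emph{Inequivalent modular tensor categories with identical $S$, $T$ and $W$}, arXiv:2609.33231.
\bibitem[MS]{MS} M. Mignard and P. Schauenburg, \emph{Modular categories are not determined by their modular data}, Lett. Math. Phys. 111 (2021).
\bibitem[Mu1]{Mu1} M. M\"uger, \emph{From subfactors to categories and topology II}, J. Pure Appl. Algebra 180 (2003).
\bibitem[Mu2]{Mu2} M. M\"uger, \emph{On the structure of modular categories}, Proc. London Math. Soc. 87 (2003).
\bibitem[My]{My} R. Myers, \emph{Excellent 1-manifolds in compact 3-manifolds}, Topology Appl. 49 (1993).
\bibitem[Sa]{Sa} S. Sawin, \emph{Direct sum decompositions and indecomposable TQFTs}, J. Math. Phys. 36 (1995).
\bibitem[Tu]{Tu} V. Turaev, \emph{Quantum invariants of knots and 3-manifolds}, de Gruyter, 1994.
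\bibitem[TV]{TV} V. Turaev and A. Virelizier, \emph{On two approaches to 3-dimensional TQFTs}, arXiv:1006.3501; \emph{Monoidal categories and topological field theory}, Birkh\"auser, 2017.
\end{thebibliography}

\end{document}
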